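\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\T}{{\bf T}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ii}{{\rm i}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cD}{{\cal D}}
\newcommand{\cW}{{\cal W}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Stable periodic orbits of nearly integrable Hamiltonian
systems without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\footnotesize
We consider real analytic, nearly integrable Hamiltonian systems with three
degrees of freedom. If the unperturbed energy surface in action space is
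nowhere ruled, then every small perturbation has spectrally stable periodic
orbits, and these become dense as the perturbation tends to zero. Neither
convexity nor genericity is assumed. Under a condition on the cubic part of
its Birkhoff normal form, a Diophantine Lagrangian torus is a limit of such
orbits. For ruled surfaces the conclusion can fail: there are analytic twist
systems, arbitrarily close to integrable ones, all of whose periodic orbits
are unstable. The stable orbits are found by an iterative normal form, by a
change of signature of the twist inside a simple resonance, and by a
variational argument.}

\tableofcontents

\section*{Introduction}

Since Poincar\'e, one of the first steps in the study of a nearly integrable
Hamiltonian
\begin{equation}\label{H}
H(\theta,I)=h(I)+P(\theta,I),\qquad (\theta,I)\in\T^n\times\R^n,
\end{equation}
has been to find its periodic orbits and to decide which of them are stable.
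In this paper a periodic orbit is called {\it stable} if it is spectrally
stable, that is, if all its Floquet multipliers lie on the unit circle. One
cannot ask for bounded linearized motions if all perturbations are allowed,
since for $P=0$ the monodromy is in general a shear.

Poincar\'e ([P], Chapters III and IV) showed that, on a torus filled with
unperturbed periodic orbits, the non-degenerate critical points of the
averaged perturbation $V$ continue to periodic orbits. To first order, the
squares of their characteristic exponents are the eigenvalues of $-AV''$.
Here $A$ is the {\it twist}, namely the restriction of $h''$ to the tangent
space of the energy surface $\{h=E\}\subset\R^n$, assumed non-degenerate.

For mere existence, no hypothesis on $V$ is needed. This goes back to
Birkhoff and Lewis [BL]; see also [BK] for convex $h$. Conley and Zehnder
[CZ] proved in this way that KAM tori are limits of periodic orbits.

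Stability depends on the signature of $A$. If $A$ is definite, as it always
is for $n=2$, then the maximum or the minimum of $V$ gives a stable orbit.
From $n=3$ on, $A$ can be indefinite, and all of Poincar\'e's orbits on a
given torus can be unstable. For instance, if $A={\rm diag}(1,-1)$ and
$V=\cos\theta_1\cos\theta_2$, then at each critical point the eigenvalues of
$AV''$ are $\pm1$ or $\pm\ii$. The types of the fixed points of nearly
integrable symplectic maps were studied by Arnaud [Ar], and other phenomena
peculiar to indefinite twist by Herman [H].

Stable orbits can also be created by modifying the system, as in the
$C^1$-generic theorems of [Ne] and [SX]. Such results say nothing about a
given Hamiltonian. To our knowledge, the following questions have remained
open for indefinite twist, already when $n=3$. {\it Does every small
perturbation have a stable periodic orbit, of some period? Is every KAM
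torus a limit of stable periodic orbits?}

We show that, for $n=3$, the answers are positive outside a very thin class
of energy surfaces, and that within this class they can be negative. Here
are the statements.

\bigskip

{\bf Nearly integrable systems.} A surface in $\R^3$ is {\it nowhere ruled}
if none of its non-empty open subsets is a union of straight segments.

\begin{theorem}\label{thA}
Let $n=3$, let $h$ be real analytic, and let $S$ be a relatively open,
nowhere ruled subset of $\{h=E\}$ on which $h'\neq0$. Fix a complex
neighborhood ${\cal U}$ of $\T^3\times S$, a compact set $S_0\subset S$ and
$d>0$. There is $\e_0>0$ such that, for every real analytic $P$ with
$\sup_{\cal U}|P|\le\e_0$, every point of $\T^3\times S_0$ lies within
distance $d$ of a stable periodic orbit of $h+P$ with energy $E$.
\end{theorem}

This applies to every analytic $h$ which is steep in the sense of
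Nekhoroshev [N], because a steep function is not constant on any segment.

\bigskip

{\bf Invariant tori.} We call $I\in\R^3$ a {\it non-degenerate point} of $h$
if $h'(I)\neq0$ and
\begin{itemize}
\item[(T)] the restriction of $h''(I)$ to the plane $h'(I)^\perp$ is
non-degenerate;
\item[(J)] $h'(I)v=h''(I)v^2=h'''(I)v^3=0$, with $v\in\R^3$, only for $v=0$.
\end{itemize}
These are Arnold's isoenergetic twist condition and Nekhoroshev's three-jet
condition. The second is automatic when the twist is definite.

\begin{theorem}\label{thB}
Let $H=E+\omega\cdot I+O(|I|^2)$ be real analytic near
${\cal T}=\T^3\times\{0\}$, with $\omega$ Diophantine. Assume that $0$ is a
non-degenerate point of the cubic Taylor polynomial of the Birkhoff normal
form of $H$. Then ${\cal T}$ is the Hausdorff limit of a sequence of stable
periodic orbits of energy $E$.
\end{theorem}

For compact energy surfaces no non-degeneracy hypothesis is left, and the
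stable orbits accumulate on most of the energy level.

\begin{theorem}\label{thC}
Let $n=3$ and let $S$ be a compact component of a regular level $\{h=E\}$ of
a real analytic $h$. Let ${\cal U}$ be as above and let $M_P$ be the
component of $\{h+P=E\}$ close to $\T^3\times S$. The points of $M_P$ outside
the closure of the union of its stable periodic orbits form a set whose
Liouville measure tends to zero with $\sup_{\cal U}|P|$.
\end{theorem}

\bigskip

{\bf Systems without stable periodic orbits.} Let $n\geq3$ and write
$I=(I_1,\hat I,I_n)$ with $\hat I\in\R^{n-2}$.

\begin{theorem}\label{thD}
For every $s>0$ there are real analytic functions $a,b$ on $\T^2$,
arbitrarily small on the complex strip of width $s$, with the following
property. For all real analytic functions $h_1,h_2$, every periodic orbit of
\begin{equation}\label{Hex}
H=I_n+h_1(\hat I)I_1+h_2(\hat I)+a(\theta_1,\theta_n)I_1+b(\theta_1,\theta_n)
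\end{equation}
has a real multiplier larger than $1$.
\end{theorem}

The choice $h=I_n+I_1I_2+\sum_{2<j<n}\pm I_j^2$ realizes a non-degenerate
twist of any indefinite signature. The system (\ref{Hex}) then has a set of
KAM tori of positive measure, but no stable periodic orbit. For $n=3$ the
energy surfaces of this $h$ are hyperbolic paraboloids. So the twist
condition cannot replace ``nowhere ruled'' in Theorem \ref{thA}, and (J)
cannot be omitted from Theorem \ref{thB}.

We do not decide the questions for all ruled surfaces. For $n\ge4$ and
indefinite twist we prove only the negative result.

\medskip

In Section \ref{s1} we state a local quantitative result, Theorem
\ref{main}, and outline its proof. Section \ref{s2} contains three auxiliary
statements. Theorem \ref{main} is proved in Sections \ref{s3} and \ref{s4},
and Theorems \ref{thA}--\ref{thC} are derived from it in Section \ref{s5}.
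Section \ref{s6}, which can be read independently, proves Theorem \ref{thD}.

\bigskip

{\bf Notations:} $\T=\R/2\pi\Z$, and $\T^n_s$ is the strip
$|{\rm Im}\,\theta_j|<s$. The real and complex Euclidean balls are $B_r(I)$
and $D_r(I)$; the center is omitted when it is $0$. For integer vectors,
$|k|=\sum|k_j|$. A function is real analytic on a complex domain if it is
holomorphic there and real at real points. Hamilton's equations are
$\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$, and
$\{f,g\}=\partial_\theta f\cdot\partial_Ig-\partial_If\cdot\partial_\theta g$.
If $H$ depends on $t\in\T$, periodic solutions have periods in $2\pi\Z$. A
{\it change of variables} is then a symplectic local diffeomorphism depending
on $t\in\T$ which maps solutions of the new system to solutions of the old
one. It maps stable periodic solutions to stable periodic solutions, even if
it is not injective.

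\section{Stable periodic orbits near a resonant torus}\label{s1}

On a fixed energy level, (\ref{H}) with $n=3$ reduces to a time-periodic
system with two degrees of freedom,
\begin{equation}\label{Ht}
H(\theta,I,t)=h(I)+P(\theta,I,t),\qquad(\theta,t)\in\T^2\times\T,\quad I\in\R^2 .
\end{equation}

\begin{theorem}\label{main}
For every $\kappa\in(0,1)$ there are $N_0,q_0$ with the following property.
Let $q\geq q_0$ be an integer, let $I_0\in\R^2$, and let $h$ and $P$ be real
analytic on $D_{1/q}(I_0)$ and on $\T^3_\kappa\times D_{1/q}(I_0)$
respectively. Assume that:
\begin{itemize}
\item[(i)] $h'(I_0)\in q^{-1}\Z^2$, and $|h^{(j)}|\le1/\kappa$ on
$D_{1/q}(I_0)$ for $1\le j\le4$;
\item[(ii)] $|\det h''(I_0)|\ge\kappa$, and
$|h''(I_0)v^2|+|h'''(I_0)v^3|\geq\kappa$ for all unit vectors $v\in\R^2$;
\item[(iii)] $|P|\le q^{-N_0}$.
\end{itemize}
Then {\rm(\ref{Ht})} has a stable periodic solution with
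$|I(t)-I_0|<1/q$ for all $t$.
\end{theorem}

The period of this solution need not be $2\pi q$, and we obtain no upper
bound for it.

\medskip

{\bf Idea of the proof of Theorem \ref{main}.} Let $h''(I_0)$ be indefinite.
Near a simple resonance, the system looks like
$$
\tfrac12x^2+\delta F(\f)-\tfrac12y^2,
$$
that is, a pendulum and a rotator whose kinetic energies have opposite signs.
The period of the librations of a pendulum increases towards the separatrix.
Where it does, the energy is a {\it concave} function of the action. So there
are librational tori with negative definite twist, and near them the
variational argument yields a stable orbit.

Three difficulties must be overcome. First, $P$ is arbitrary, so $\delta$
might be smaller than the neglected terms for every resonance. We prove an
alternative. Either some resonant Fourier coefficient of $P$ is almost as
large as $P$ on its own resonance curve, or a change of variables makes $P$
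smaller on a smaller domain. If the second case occurs forever, we obtain in
the limit a periodic orbit with all multipliers equal to $1$. (That the
absence of obstructions makes a normalization scheme converge is a classical
principle, see [R\"u].)

Second, the coefficient of $x^2$ vanishes if the resonant vector is a null
vector of $h''$. The cubic term in (ii) allows us to avoid this by moving
along the resonance curve.

Third, $F$ may have degenerate critical points. The twist of librational tori
has been analyzed in depth in [BC] for generic potentials. We need much less
information, but for every $F$; it is given by Lemma \ref{libr}.

\section{Definite twist and auxiliary Lemmata}\label{s2}

The first statement is the definite case, which we do not claim as new
(compare [P], [Ar]). Since we need a smallness condition of polynomial type,
a proof is given in the Appendix.

\begin{proposition}\label{def}
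Let $\eta>0$ be small enough, depending only on $n$. Let $h$ be smooth on
$B_\eta\subset\R^n$, with $|h'''|\le\eta^{-1}$ and, for one choice of the
sign, $\eta\le\pm h''\le\eta^{-1}$. Let $P$ be smooth on
$\T^n\times B_\eta\times\T$, with first and second derivatives in
$(\theta,I)$ bounded by $\eta^{25}$. Then $h+P$ has a stable periodic solution
in $\T^n\times B_\eta$.
\end{proposition}

Next we find, for an arbitrary potential, a libration which stays away from
the equilibria and whose period increases with the energy.

\begin{lemma}\label{libr}
Let $F:\R\to\R$ be smooth and $2\pi$-periodic, with $\max F-\min F=1$ and
$|F''|\le B$, where $B\ge1$. Put $G_0(\f,\xi)=\xi^2/2+F(\f)$. There is a closed
orbit $\Gamma\subset\R^2$ of $G_0$, of energy $e_*$, such that the period
$T(e)$ of the neighboring orbits of energy $e$ satisfies
$$
T'(e_*)\geq1,\qquad T(e_*)\le CB^{3/2}.
$$
Moreover $|\xi|\le\sqrt2$ and $|\nabla G_0|\geq cB^{-3/2}$ on $\Gamma$, and
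$\Gamma$ has length at least $cB^{-1/2}$. The constants $c,C>0$ are absolute.
\end{lemma}

\pf The image under $F$ of the set $\{|F'|\le1/8\}$ has measure at most
$2\pi/8<1$. So there is $e_0\in(\min F,\max F)$ such that $|F'|>1/8$ wherever
$F=e_0$. Let $(\f_-^0,\f_+^0)$ be a component of $\{F<e_0\}$; its length is
less than $2\pi$. Continue its endpoints to inverse branches $\f_\pm(u)$ of
$F$, on the maximal interval $e_0\le u<e_1$ on which
$F'(\f_-(u))<0<F'(\f_+(u))$. Then $e_1\le\max F$, and
$$
W(u):=\frac1{|F'(\f_-(u))|}+\frac1{|F'(\f_+(u))|}\longrightarrow\infty
\qquad\hbox{as }u\to e_1 .
$$
Within distance $1/(16B)$ of $\f^0_\pm$ we have $|F'|>1/16$. Hence, with
$d:=1/(256B)$, we have $e_1>e_0+d$ and $W\le32$ on $[e_0,e_0+d]$.

Put $W_*:=2\pi d^{-3/2}>32$ and let $e_*$ be the {\it first} point at which
$W=W_*$. Then $d<e_*-e_0\le1$. For $e_0<e<e_1$ the orbit with turning points
$\f_\pm(e)$ has period $T=\sqrt2\,(T_1+T_2)$, where
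$$
T_1(e)=\int_{\f_-^0}^{\f_+^0}\frac{d\f}{\sqrt{e-F(\f)}},\qquad
T_2(e)=\int_0^{e-e_0}\frac{W(e-s)}{\sqrt s}\,ds .
$$
We have $T_1'(e_*)\geq-\pi d^{-3/2}=-W_*/2$. Differentiating $T_2$ and
integrating by parts gives Marchaud's formula
$$
T_2'(e)=\frac{W(e)}{\sqrt{e-e_0}}
+\frac12\int_0^{e-e_0}\frac{W(e)-W(e-s)}{s^{3/2}}\,ds .
$$
At $e=e_*$ the integrand is non-negative, so $T_2'(e_*)\ge W_*$ and
$T'(e_*)\geq1$. Also $T_1(e_*)\le2\pi d^{-1/2}$ and $T_2(e_*)\le2W_*$.

Let $\Gamma$ be the orbit of energy $e_*$. On it $\xi^2=2(e_*-F)\le2$. Over
$[\f_-^0,\f_+^0]$ we have $|\xi|\geq\sqrt{2d}$, and on the rest of $\Gamma$ we
have $|F'|\geq1/W_*$. This gives the bounds on the gradient and on the length.
\qed

The last Lemma is the classical flecnode criterion of Monge, Salmon and
Cayley.

\begin{lemma}\label{ruled}
Let $h$ and $S$ be as in Theorem \ref{thA}. The non-degenerate points of $h$
form an open subset of $S$ of full area.
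\end{lemma}

\pf Openness is clear. After permuting the coordinates, $S$ is locally a graph
$I_3=-g(I_1,I_2)$ over a disc, and $h-E$ is the product of $I_3+g$ and a
non-vanishing function. Such a factor does not affect (T) and (J). They
therefore become
\begin{equation}\label{TJ}
\det g''\ne0,\qquad |g''v^2|+|g'''v^3|\neq0\quad\hbox{for }v\in\R^2\setminus\{0\}.
\end{equation}
On no open set is there a unit vector field $v$ with $g''v^2=0$ and
$\nabla_vv=0$. Indeed its integral curves would be segments on which $g$ is
affine.

Suppose that $\det g''\equiv0$. Since $S$ is not planar, on some open set
$g''$ has rank one, with kernel spanned by a unit field $v$. Differentiating
$g''v=0$ gives $g'''(u,v,w)=-g''(\nabla_uv,w)$ for all $u,w$. Taking $w=v$
we get $g'''(v,v,\cdot)=0$. Taking $u=v$ we then get $\nabla_vv\in\ker g''$.
As $\nabla_vv\perp v$, it follows that $\nabla_vv=0$, which is excluded. So,
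by analyticity, $\det g''\ne0$ almost everywhere.

Where $\det g''>0$, (\ref{TJ}) holds. On a small disc where $\det g''<0$, the
null directions are spanned by two analytic unit fields. Suppose that one of
them satisfies $g'''v^3\equiv0$. Differentiating $g''v^2=0$ along $v$ gives
$g''(v,\nabla_vv)=0$. The vector $g''v$ is non-zero and orthogonal to $v$, so
again $\nabla_vv=0$, which is excluded. Hence $g'''v^3\neq0$ almost everywhere,
for both fields. \qed

\section{Normal forms near a resonant torus}\label{s3}

In this section and in the next one $\kappa$ is fixed, and $c,C$ denote
positive constants depending only on $\kappa$. We use an integer $N$ and a
large parameter $\la$, and we set
$$
\e:=\la^{-N},\qquad\rho:=\la^{-3},\qquad\cW(s,r):=\T^3_s\times D_r .
$$
We write $X=\tO(\e^\alpha)$ if $|X|\le\la^C\e^\alpha$. A smooth function is
{\it tame} if it and each of its derivatives are $\tO(1)$, with an exponent $C$
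that may depend on the order. Only finitely many orders will matter.

The exponents $C$ {\it never depend on $N$}. So a quantity $\tO(\e^{1/2})$ is
smaller than any prescribed power of $1/\la$ when $N$ is large. Finitely many
requirements of this kind fix $N=N(\kappa)$. All statements are then meant for
$\la$ larger than a constant depending on $\kappa$ and $N$.

\begin{definition}
The Hamiltonian {\rm(\ref{Ht})} has {\em level} $\la$ if $h$ and $P$ are real
analytic on $\cW(1/\la,\rho)$, with $|P|\le\e$ and $h'(0)=0$, and if
\begin{equation}\label{lev}
\begin{gathered}
\sup_{D_\rho}|h^{(j)}|\le\frac2\kappa-\frac1\la\quad(j=2,3,4),\qquad
\det h''(0)\le-\frac\kappa2-\frac1\la,\\
|h''(0)v^2|+|h'''(0)v^3|\geq\frac1\la\quad\hbox{for all unit }v\in\R^2 .
\end{gathered}
\end{equation}
\end{definition}

Let $H$ have level $\la$ and write
$P=\sum P_{k,l}(I)e^{\ii(k\cdot\theta+lt)}$. Then
\begin{equation}\label{four}
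|P_{k,l}|\le\e\,e^{-(|k|+|l|)/\la}.
\end{equation}
Since $|h'|\le C\la^{-3}$ on $D_\rho$,
\begin{equation}\label{lne0}
|k\cdot h'(I)+l|\geq1/2\qquad\hbox{if }|k|\le\la^2,\ l\neq0 .
\end{equation}
On $D_\rho$ we have $h''=h''(0)+O(\rho)$, and $|h''(0)^{-1}|\le C$. So $h'$ is
injective, and for $r=c\rho$ it has a real analytic inverse
${\cal I}:D_r\to D_{\rho/2}$, whose first and second derivatives are bounded
by $C$.

We shall use Lie transformations. Put
$\cD:=\partial_t+h'(I)\cdot\partial_\theta$. Let $Q$ and $\chi=\tO(\e)$ be real
analytic, and let $\Phi^s$ be the Hamiltonian flow of $\chi$ at frozen $t$.
If the widths of the domain are reduced by at least $\la^{-C}$, Cauchy's
estimates show that $\Phi^s$ is defined for $0\le s\le1$ and is
$\tO(\e)$-close to the identity in $C^2$. By Taylor's formula in the extended
phase space, $\Phi^1$ transforms $h+Q$ into
\begin{equation}\label{lie}
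h+Q-\cD\chi+\int_0^1\{Q-(1-s)\cD\chi,\chi\}\circ\Phi^s\,ds .
\end{equation}

\subsection{Split resonances}

For $k\in\Z^2\setminus\{0\}$, the resonance curve $k\cdot h'(I)=0$ is
parametrized by $\sigma\mapsto{\cal I}(\sigma w)$, where $w$ is a unit vector
orthogonal to $k$. We select an arc of it on which $k$ is not a null vector.
This is the only place where the cubic condition is used.

\begin{lemma}\label{arc}
One can choose $w=w_k$, depending only on the line $\R k$, so that a unit
vector $v\in\R k$ satisfies
$$
|h''({\cal I}(\sigma w_k))v^2|\geq c\la^{-4}\qquad\hbox{for }r/4\le\sigma\le r/2 .
$$
\end{lemma}

\pf Put $A=h''(0)$ and $\alpha(\sigma)=h''({\cal I}(\sigma w))v^2$. Then
$\alpha'(0)=h'''(0)(v,v,A^{-1}w)$ and $|\alpha''|\le C$. From
$Av=\alpha(0)v+(Av\cdot w)w$ we obtain
$$
h'''(0)v^3=\alpha(0)\,h'''(0)(v,v,A^{-1}v)+(Av\cdot w)\,\alpha'(0).
$$
By (\ref{lev}), $|\alpha(0)|+|\alpha'(0)|\geq c/\la$. Choose the sign of $w$ so
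that $\alpha(0)\alpha'(0)\geq0$. Then
$|\alpha(\sigma)|\ge c\sigma/\la-C\sigma^2$ for $0<\sigma<r$, and
$r=c\la^{-3}$. \qed

By the two-constants theorem ([Ra], Section 4.3) there is an absolute constant
$\nu\in(0,1/2]$ with the following property. If a holomorphic function is
bounded by $M_1$ on the disc $|\sigma|<r$ and by $M_2$ on $[r/4,r/2]$, then it
is bounded by $M_1^{1-\nu}M_2^\nu$ for $|\sigma|\le r/2$. Put $m:=5/\nu$.

\begin{definition}\label{split}
A Hamiltonian of level $\la$ is {\em split} if there are $k\in\Z^2$, with
$0<|k|\le\la^2$, and $\sigma\in[r/4,r/2]$ such that
$$
|P_{k,0}({\cal I}(\sigma w_k))|\geq\la^{-m}\e .
$$
\end{definition}

\subsection{The iterative step}

\begin{proposition}\label{step}
There is $\Lambda=\Lambda(\kappa)\geq4$ such that a Hamiltonian of level $\la$
which is not split is transformed into one of level $\Lambda\la$ by a change
of variables which is $1/\la$-close to the identity in $C^2$.
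\end{proposition}

\pf For $0<|k|\le\la^2$ put $f_k=P_{k,0}\circ{\cal I}$. Integrating the
derivative of $f_k$ in the direction of $k$, we write, for $\omega\in D_{r/2}$,
$$
f_k(\omega)=f_k\big((\omega\cdot w_k)w_k\big)+(k\cdot\omega)\,Q_k(\omega).
$$
Here $Q_k$ is holomorphic, and $|Q_k|\le C\la^3\e\,e^{-|k|/\la}$ by
(\ref{four}) and Cauchy's estimate. Since $H$ is not split, (\ref{four}) and
the two-constants theorem give
\begin{equation}\label{small}
\big|f_k\big((\omega\cdot w_k)w_k\big)\big|\le\la^{-5}\e\,e^{-|k|/(2\la)} .
\end{equation}
Choose $c_1=c_1(\kappa)\in(0,1)$ with $h'(D_{c_1\rho})\subset D_{r/2}$. On
$\cW(1/(2\la),c_1\rho)$ define the real analytic function
$$
\chi=\sum_{|k|+|l|\le\la^2,\ l\ne0}
\frac{P_{k,l}(I)\,e^{\ii(k\cdot\theta+lt)}}{\ii(k\cdot h'(I)+l)}
-\ii\sum_{0<|k|\le\la^2}Q_k(h'(I))\,e^{\ii k\cdot\theta}.
$$
By (\ref{lne0}), $\chi=\tO(\e)$. We have $P-\cD\chi=P_{0,0}+R$, where $R$ has
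two parts. The first consists of at most $C\la^4$ harmonics with coefficients
(\ref{small}). The second consists of the harmonics of $P$ with
$|k|+|l|>\la^2$, whose sum is at most $C\la^3e^{-\la/4}\e$. Thus
$|R|\le C\e/\la$.

By (\ref{lie}), the new Hamiltonian on $\cW(1/(3\la),c_1\rho/2)$ is $h_++P_+$,
where
$$
h_+=h+P_{0,0},\qquad|P_+|\le C\e/\la+\tO(\e^2)\le C\e/\la .
$$
On $D_{c_1\rho/2}$ the derivatives of $P_{0,0}$ of order at most $4$ are
$\tO(\e)$. So $h_+$ has a real critical point at distance $\tO(\e)$ from $0$,
and we translate it to the origin.

Fix $\Lambda\geq4$ with $\Lambda^{-3}\le c_1/4$. The new domain contains
$\cW(1/(\Lambda\la),(\Lambda\la)^{-3})$, and
$C\e/\la\le(\Lambda\la)^{-N}$ for large $\la$. The left-hand sides in
(\ref{lev}) have deteriorated by at most $\tO(\e)\le\la^{-2}$. This is less
than the gain $1/\la-1/(\Lambda\la)$ on the right-hand sides. \qed

\subsection{Averaging at a split resonance}

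\begin{proposition}\label{nf}
If $H$ has level $\la$ and is split, a change of variables brings it to the
form
\begin{equation}\label{Hres}
\bar h(x,y)+Z(\f,x,y)+R(\f,\psi,x,y,t),
\end{equation}
with angles $(\f,\psi)\in\T^2$ and actions $|x|,|y|<\la^{-C}$, where:
\begin{itemize}
\item[(a)] $\bar h$, $Z/\e$ and $R/\e^{27}$ are tame;
\item[(b)] $\partial_x\bar h(0)=0$, $|\partial_x^2\bar h(0)|\geq\la^{-C}$ and
$\det\bar h''(0)\le-c$;
\item[(c)] $\delta:=\max Z(\cdot,0,0)-\min Z(\cdot,0,0)\geq\la^{-C}\e$.
\end{itemize}
\end{proposition}

\pf Take $k,\sigma$ as in Definition \ref{split}. Put
$I_*={\cal I}(\sigma w_k)$ and let $k_0$ be a primitive vector of
$\Z^2\cap\R k$. If $k'\in\Z^2\setminus\Z k_0$, then
$$
|k'\cdot h'(I_*)|=\sigma|k'\cdot w_k|
\geq\sigma\,\frac{|\det(k_0,k')|}{|k_0|}\geq c\la^{-5}.
$$
For $|k'|\le\la^2$, the function $k'\cdot h'$ varies by at most $C\la^{-6}$ on
$D_{\la^{-8}}(I_*)$. Together with (\ref{lne0}), this gives on that ball
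\begin{equation}\label{div}
|k'\cdot h'(I)+l|\geq c\la^{-5}\qquad\hbox{if }
(k',l)\notin\Z(k_0,0),\quad|k'|+|l|\le\la^2 .
\end{equation}
Let $\Pi$ be the projection onto the harmonics in $\Z(k_0,0)$. It is an
average over translations, so it does not increase sup norms.

We construct forms $h+Z_j+R_j$, $1\le j\le27$, with $Z_j=\Pi Z_j=\tO(\e)$ and
$R_j=\tO(\e^j)$. We start from $Z_1=0$, $R_1=P$ on
$\T^3_{1/\la}\times D_{\la^{-8}}(I_*)$, and at each step we give up one
hundredth of the initial widths. By (\ref{div}) there is $\chi_j=\tO(\e^j)$
such that $\cD\chi_j$ is the part of $R_j-\Pi R_j$ with $|k'|+|l|\le\la^2$. On
the reduced strip, the remaining part is at most $\la^Ce^{-c\la}$. So
(\ref{lie}) yields $Z_{j+1}=Z_j+\Pi R_j$ and $R_{j+1}=\tO(\e^{j+1})$. At the end
we have $R=R_{27}$ and $Z=Z_{27}=\Pi P+\tO(\e^2)$.

Choose $U\in SL(2,\Z)$ with first row $k_0$ and entries of modulus at most
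$\la^2$. Set
$$
(\f,\psi)=U\theta,\qquad I=I_*+U^{T}(x,y),\qquad\bar h(x,y)=h(I)-h(I_*).
$$
Property (a) follows from Cauchy's estimates. Since
$\partial_x=k_0\cdot\partial_I$, property (b) follows from Lemma \ref{arc} and
(\ref{lev}). Finally, $Z(\cdot,0,0)$ has a Fourier coefficient of non-zero
index equal to $P_{k,0}(I_*)+\tO(\e^2)$. Hence $\delta\geq\la^{-m}\e/2$. \qed

\section{Periodic orbits inside a split resonance}\label{s4}

\subsection{The librational tori}

\begin{proposition}\label{inside}
The Hamiltonian {\rm(\ref{Hres})} has a stable periodic solution.
\end{proposition}

\pf We use repeatedly the following form of the implicit function theorem.
Suppose that an equation is tame within distance $\la^{-C}$ of a solution, and
that its derivative with respect to the unknown has modulus at least
$\la^{-C}$ at that solution. Then the implicit function exists and is tame on a
neighborhood of size $\la^{-C'}$.

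Put $a=\partial_x^2\bar h(0)$. Replacing $H(\cdot,t)$ by $-H(\cdot,-t)$ reverses
time and does not affect stability. So we may assume $a>0$.

\medskip\noindent{\it Step 1: rescaling.}
Let $X(y)$ be the tame solution of $\partial_x\bar h(X(y),y)=0$ with $X(0)=0$,
and put $\hat h(y)=\bar h(X(y),y)$. By (b),
\begin{equation}\label{hhat}
\hat h''(0)=\frac{\det\bar h''(0)}{a}\le-\la^{-C}.
\end{equation}
For $\f\in\R$, $|\xi|\le2$ and $|y|,|\mu|\le\la^{-C}$ define
$$
G(\f,\xi;y,\mu)=\frac{\xi^2}a\int_0^1(1-s)\,
\partial_x^2\bar h(X(y)+s\mu\xi,y)\,ds+\frac1\delta Z(\f,X(y)+\mu\xi,y).
$$
By (a)--(c), $G$ is tame in its four arguments. At $y=\mu=0$ it equals
$G_0=\xi^2/2+F(\f)$, where $F=Z(\cdot,0,0)/\delta$. For
\begin{equation}\label{mu}
\mu=\sqrt{\delta/a},\qquad x=X(y)+\mu\xi,
\end{equation}
Taylor's formula gives $\bar h+Z=\hat h(y)+\delta G$. This value of $\mu$
satisfies $\la^{-C}\e^{1/2}\le\mu\le\la^C\e^{1/2}$.

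\medskip\noindent{\it Step 2: action-angle variables for $G$.}
Here $y$ and $\mu$ are free parameters. Apply Lemma \ref{libr} to $F$, with
$B=\la^C$. The length of $\Gamma$ is at most $T(e_*)\max_\Gamma|\nabla G_0|$, so it
lies between $\la^{-C}$ and $\la^C$. Let $\zeta:\T\to\Gamma$ be a parametrization
with constant speed, oriented by the flow. Then $\zeta'$ is a constant multiple
of the normalized Hamiltonian vector field at $\zeta$. Differentiating this
relation shows that $\zeta$ is tame; we translate $\Gamma$ by a period of $F$ so
that $|\f|\le4\pi$ on it.

For $|e-e_*|,|y|,|\mu|\le\la^{-C}$ we solve
$$
G\big(\zeta(u)+s\nabla G_0(\zeta(u));y,\mu\big)=e
$$
for $s$. This gives a tame parametrization $(u,e)\mapsto(\f,\xi)$, $u\in\T$, of
the level curves near $\Gamma$. Write $d\f\wedge d\xi=\Delta\,du\wedge de$. At
$e=e_*$, $y=\mu=0$ we have $\Delta=|\zeta'|/|\nabla G_0|$. So, after shrinking the
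ranges, $\Delta$ is tame and $\Delta\geq\la^{-C}$. The period, the angle and the
action are
$$
T=\int_0^{2\pi}\Delta\,du,\qquad
\vartheta=\frac{2\pi}T\int_0^u\Delta\,du',\qquad
j=\frac1{2\pi}\oint\xi\,d\f .
$$
They are tame, $\partial_ej=T/2\pi$, and $d\f\wedge d\xi=d\vartheta\wedge dj$.
Inverting, we express $\f$ and $\xi$ as tame functions of $(\vartheta,j,y,\mu)$,
and $e$ as a tame function of $(j,y,\mu)$.

By Lemma \ref{libr} and tameness, $\partial_eT\ge1/2$ after a further shrinking
by a power of $\la$. Hence
\begin{equation}\label{ejj}
\partial_j^2e=-\frac{4\pi^2\,\partial_eT}{T^3}\le-\la^{-C}
\end{equation}
for $|j-j_*|,|y|,|\mu|\le\la^{-C}$, where $j_*$ is the action of $\Gamma$.

\medskip\noindent{\it Step 3: the second angle.}
From now on $\mu$ and $x$ are given by (\ref{mu}). On each annulus
$y={\rm const}$ the form $x\,d\f-\mu j\,d\vartheta$ is closed. Its period
vanishes, by the definition of $j$ and because $\oint d\f=0$. Let $\Sigma$ be its
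primitive which vanishes at $(\vartheta,j)=(0,j_*)$. In the variables
$(\vartheta,j,y)$ we then have
$$
x\,d\f-\mu j\,d\vartheta=d\Sigma+b\,dy,\qquad
b:=x\,\partial_y\f-\partial_y\Sigma,
$$
and $b$ is tame and periodic in $\vartheta$. Put $J=\mu(j-j_*)$ and
$\tilde\psi=\psi-b$. Taking exterior derivatives,
$$
d\f\wedge dx+d\psi\wedge dy=d\vartheta\wedge dJ+d\tilde\psi\wedge dy .
$$
So $(\vartheta,\tilde\psi,J,y)\mapsto(\f,\psi,x,y)$ is a change of variables.
Since $\e/\mu=\tO(\e^{1/2})$, it is defined for $(J,y)\in B_\e$. Its first
derivatives are $\tO(\e^{-1/2})$ and its second derivatives are
$\tO(\e^{-1})$.

\medskip\noindent{\it Step 4: the new twist.}
In these variables (\ref{Hres}) becomes $K(J,y)+\tilde R$, where
$$
K=\hat h(y)+\delta\,e(j_*+J/\mu,y,\mu),\qquad
K''=\begin{pmatrix}a\,\partial_j^2e&a\mu\,\partial_j\partial_ye\\
a\mu\,\partial_j\partial_ye&\hat h''+\delta\,\partial_y^2e\end{pmatrix}.
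$$
By (\ref{hhat}) and (\ref{ejj}), on $B_\e$ both diagonal entries lie in
$[-\la^C,-\la^{-C}]$. The off-diagonal entries are $\tO(\e^{1/2})$. Moreover
$K'''=\tO(\e^{-1/2})$, and the first and second derivatives of $\tilde R$ are
$\tO(\e^{26})$. For large $N$ it follows that
$$
\e\le-K''\le\e^{-1},\qquad|K'''|\le\e^{-1},\qquad\|\tilde R\|_{C^2}\le\e^{25}.
$$
Proposition \ref{def}, with $\eta=\e$, gives a stable periodic solution. \qed

\subsection{Proof of Theorem \ref{main}}

If $\det h''(I_0)>0$, then for large $q_0$ and $N_0$ Proposition \ref{def}
applies directly on the ball of radius $\eta=1/(2q)$ about $I_0$. So let
$\det h''(I_0)<0$, and take $N_0\geq2N+2$.

Write $h'(I_0)=p/q$. Passing to rotating angles, and rescaling the actions and
the time, we get the equivalent Hamiltonian
$$
H_0(\theta,I,t)=q^2H(\theta+pt,\,I_0+I/q,\,qt)-p\cdot I,\qquad I\in D_1 .
$$
Its integrable part has a critical point at $0$. Its derivatives of order
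$2,3,4$ are those of $h$ multiplied by $1,q^{-1},q^{-2}$. Since
$|p|\le Cq$, the perturbation is analytic on a strip of width $c/q$, and it is
bounded by $q^{-2N}$. So, for large $q$, $H_0$ has level $\la_0:=q^2$. It suffices
to find a stable periodic solution of $H_0$ with $|I|<1$.

Apply Proposition \ref{step} as long as possible. We obtain Hamiltonians
$H_i=h_i+P_i$ of levels $\la_i=\Lambda^i\la_0$. If some $H_i$ is split, we conclude
by Propositions \ref{nf} and \ref{inside}.

Suppose that no $H_i$ is split. Let $\Psi_i$ be the composition, at $t=0$, of the
changes of variables leading from $H_0$ to $H_i$. Since
$\sum1/\la_i\le2/\la_0$, the chain rule bounds $D\Psi_i$, $(D\Psi_i)^{-1}$ and
$D^2\Psi_i$ uniformly in $i$, on the real domain of $H_i$.

Let $f_i$ be the time-$2\pi$ map of $H_i$ and let $o$ be the point $\theta=0$,
$I=0$. For $0\le t\le2\pi$ the solution of $H_i$ issuing from $o$ stays within
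$\la_i^{C-N}$ of $o$, hence in the domain. Therefore
$$
f_i(o)\to o,\qquad
Df_i(o)-\begin{pmatrix}{\bf 1}&2\pi h_i''(0)\\0&{\bf 1}\end{pmatrix}\to0,
$$
and $f_0\circ\Psi_i=\Psi_i\circ f_i$ near $o$. Along a subsequence, the points
$z_i=\Psi_i(o)$ converge to a point $z$, and $f_0(z)=z$. The corresponding
solution satisfies $|I|\le\la_0^{-3}$. Finally, $Df_0(z_i)$ is conjugate to
$$
D\Psi_i(o)^{-1}\,D\Psi_i(f_i(o))\,Df_i(o),
$$
and the product of the first two factors tends to the identity. So the
characteristic polynomial of $Df_0(z)$ is $(\tau-1)^4$. The periodic solution
through $z$ is stable. \qed

\section{Autonomous systems with three degrees of freedom}\label{s5}

We recall the isoenergetic reduction (see [AKN]). Write $I=(\bar I,I_3)$.
Where $\partial_{I_3}H\neq0$, the equation $H=E$ can be solved as
$I_3=-K(\theta_1,\theta_2,\bar I,\theta_3)$. The orbits of energy $E$,
parametrized by $t=\theta_3$, are the solutions of the time-periodic Hamiltonian
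$K$. The period maps of $K$ are Poincar\'e maps of $H$ on the energy level, or
their inverses. The two remaining multipliers of a periodic orbit of $H$ equal
$1$. So stable periodic solutions of $K$ give stable periodic orbits of $H$.

\medskip\noindent{\bf Proof of Theorem \ref{thA}:}
By compactness it is enough to approximate a single point
$(\theta^0,I^0)\in\T^3\times S$, and we may move $I^0$ slightly. By Lemma
\ref{ruled} we may assume that $I^0$ is non-degenerate. Near $I^0$, after
permuting the coordinates, $S$ is a graph $I_3=-g(\bar I)$ satisfying (\ref{TJ}).
Since $g'$ is a local diffeomorphism, we may also assume that the components of
$(g'(\bar I^0),1)$ are rationally independent.

By the implicit function theorem, $K=g+\tilde P$ with
$|\tilde P|\le C\sup_{\cal U}|P|$ on a fixed complex neighborhood of
$\T^3\times\{\bar I^0\}$. For every large $q$ there is $I_0$ with
$|I_0-\bar I^0|\le C/q$ and $g'(I_0)\in q^{-1}\Z^2$. Hypotheses (i) and (ii) of
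Theorem \ref{main} hold with $\kappa$ independent of $q$. So, if
$C\sup_{\cal U}|P|\le q^{-N_0}$, there is a stable periodic orbit whose actions
stay within $O(1/q)$ of $I^0$.

Fix $\tau_0$ so that every orbit segment of duration $\tau_0$ of the linear flow
with frequency $(g'(\bar I^0),1)$ is $d/2$-dense in $\T^3$. The angles of our
orbit follow such a segment with an error $O(\tau_0/q)$. It remains to fix $q$
large, and then $\e_0$. \qed

\noindent{\bf Proof of Theorem \ref{thB}:}
We use the Birkhoff normal form at a Diophantine torus (see [EFK]). There are
$s>0$ and a formal series in $I$, with Taylor polynomials $h_L$, having the
following property. For every $L$, a real analytic symplectic map
$(\theta+O(|I|),I+O(|I|^2))$, defined on some $\T^3_s\times D_{r_L}$, brings $H$
to the form $h_L(I)+O(|I|^{L+1})$.

Since $\omega_3\ne0$, the reduced Hamiltonian is
$g_L(\bar I)+O(|\bar I|^{L+1})$, where $I_3=-g_L(\bar I)$ solves $h_L=E$. For
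$L\geq4$ the $4$-jet of $g_L$ at $0$ is independent of $L$ and satisfies
(\ref{TJ}). So there is $\kappa<s/2$, {\it independent of $L$}, such that the
inequalities in (i) and (ii) hold on a neighborhood of $0$, which may depend on
$L$. Now fix $L\geq\max\{4,N_0(\kappa)\}$.

As in [CZ] and [BBV], we use resonant tori whose distance from ${\cal T}$ is
at most of the order of the inverse of the period. For large $q$ choose $I_0$ with
$|I_0|\le C/q$ and $g_L'(I_0)\in q^{-1}\Z^2$. On $D_{1/q}(I_0)$ the remainder is
$O(q^{-L-1})$, so (iii) holds for large $q$. Theorem \ref{main} gives stable
periodic orbits within $O(1/q)$ of ${\cal T}$. Any Hausdorff limit of these
orbits is a non-empty compact invariant subset of ${\cal T}$. By minimality it
is the whole of ${\cal T}$. \qed

\noindent{\bf Proof of Theorem \ref{thC}:}
A closed analytic surface in $\R^3$ which contains a segment contains the whole
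line. So $S$ is nowhere ruled, and by Lemma \ref{ruled} almost all its points are
non-degenerate. At these points the Gauss map is a local diffeomorphism. Hence
there is a compact set $S_0$ of non-degenerate points, with complement of
arbitrarily small area, on which $|k\cdot h'(I)|\geq\gamma|k|^{-3}$ for some
$\gamma>0$ and all $k\in\Z^3\setminus\{0\}$.

The isoenergetic KAM theorem ([AKN], [P\"o], [BH]) states the following, as
$\sup_{\cal U}|P|\to0$ and uniformly in $I^0\in S_0$. There is an invariant
Lagrangian torus $\theta\mapsto(\theta+u(\theta),I^0+v(\theta))$ in $M_P$, on which
$\dot\theta=(1+o(1))h'(I^0)$ with a constant scalar factor. The functions $u,v$
tend to zero on a fixed complex strip. The measure of the union of these tori
tends to that of $\T^3\times S_0$.

The symplectic map
$$
(\theta,I)\mapsto\big(\theta+u(\theta),\ I^0+v(\theta)+({\bf 1}+Du(\theta))^{-T}I\big)
$$
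brings $H$ to the form required in Theorem \ref{thB}. In these variables
$H=h(I^0+I)+o(1)$ on a fixed complex domain. The cubic normal form is obtained by
solving two cohomological equations, with uniformly Diophantine frequencies and
with right-hand sides $o(1)$. It therefore converges, uniformly in $I^0$, to the
cubic Taylor polynomial of $h$ at $I^0$. Non-degeneracy is an open condition, so
for small $P$ Theorem \ref{thB} applies to all these tori. \qed

\section{Systems without stable periodic orbits}\label{s6}

The Hamiltonian (\ref{Hex}) is a lift of a family of non-conservative equations
on the circle. The use of such lifts to build examples with indefinite twist is
due to Herman [H]. Here the term $b$ serves to prevent every neutral periodic
solution on the circle from lifting to a periodic orbit.

\medskip\noindent{\bf Proof of Theorem \ref{thD}:}
Along an orbit of (\ref{Hex}), $\hat I$ is constant and $\dot\theta_n=1$. With
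$t=\theta_n$, $x=\theta_1$ and $c=h_1(\hat I)$ we have
\begin{equation}\label{circle}
\dot x=c+a(x,t),\qquad\dot I_1=-\partial_xa(x,t)\,I_1-\partial_xb(x,t).
\end{equation}
Let $x(t;x_0,c)$ be the solution of the first equation with $x(0)=x_0$, and put
$$
M(t)=\partial_{x_0}x(t)=\exp\int_0^t\partial_xa(x(t'),t')\,dt' .
$$
For $t>0$ we have $\partial_cx(t)=M(t)\int_0^tM^{-1}>0$, and $x(t)\to\pm\infty$ as
$c\to\pm\infty$. So for all integers $p$ and $q\geq1$ the equation
$x(2\pi q)=x_0+2\pi p$ has a unique solution $c=c_{p,q}(x_0)$. It is analytic and
$2\pi$-periodic in $x_0$. Differentiating the equation, we see that
\begin{equation}\label{neutral}
M(2\pi q)=1\quad\Longleftrightarrow\quad c_{p,q}'(x_0)=0 .
\end{equation}
Let ${\cal B}$ be the Banach space of bounded real analytic functions on
$\T^2_s$.

\medskip\noindent{\it Choice of $a$.}
The set of $a\in{\cal B}$ for which $c_{p,q}$ is not constant is open. We claim
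that it is dense. If $c_{p,q}$ is constant, then for this value of $c$ all
solutions trace closed curves in $\T^2$. Take two disjoint such curves, and a real
trigonometric polynomial $u$ which is positive on one and negative on the other.
Replace $a$ by $a+\tau u$. At $\tau=0$,
$$
\partial_\tau c_{p,q}(x_0)=-\int_0^{2\pi q}\frac{u(x(t),t)}{M(t)}\,dt\Big/
\int_0^{2\pi q}\frac{dt}{M(t)} .
$$
This has opposite signs for the two curves, which proves the claim. By Baire's
theorem there is an arbitrarily small $a$ for which no $c_{p,q}$ is constant.
Fix it. By analyticity, only countably many triples $(p,q,x_0)$, $x_0\in\T$,
satisfy $c_{p,q}'(x_0)=0$.

\medskip\noindent{\it Choice of $b$.}
To each of these triples associate the continuous linear functional
$$
\ell(b)=\int_0^{2\pi q}M(t)\,\partial_xb(x(t),t)\,dt,\qquad b\in{\cal B}.
$$
The curve $(x(t),t)$ has as image an embedded circle in $\T^2$, transverse to the
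$x$-direction. So some smooth function has $x$-derivative equal to $1$ on it.
Approximating this function in $C^1$ by a trigonometric polynomial shows that
$\ell\ne0$. By Baire's theorem there is an arbitrarily small $b$ on which none of
these functionals vanishes.

\medskip\noindent{\it Conclusion.}
A periodic orbit of (\ref{Hex}) has a period $2\pi q$, and $c=c_{p,q}(x_0)$ for
some $p$. By (\ref{circle}), $\frac d{dt}(MI_1)=-M\,\partial_xb$. If
$M(2\pi q)=1$, then by (\ref{neutral}) the triple $(p,q,x_0)$ is one of those
above, and the periodicity of $I_1$ gives $\ell(b)=0$. This is excluded, so
$M(2\pi q)\neq1$.

The variations with $\delta\hat I=0$ and $\delta\theta_n=0$ form an invariant
subspace of the monodromy. On it, $\delta\theta_1$ is multiplied by $M(2\pi q)$. So
this positive number is a multiplier. Its inverse is one too, since the monodromy
is symplectic. \qed

\section{Appendix: Proof of Proposition \ref{def}}

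We use the Birkhoff--Lewis reduction to a function on a resonant torus ([BL],
[CZ], [BBV]), and then compute the multipliers at its maximum. Constants depend
only on $n$. Reversing time if necessary, we assume $h''>0$.

The set $h'(B_{\eta/2})$ contains a ball of radius $\eta^2/2$. So, with
$q=\lceil\eta^{-3}\rceil$, there are $I_0\in B_{\eta/2}$ and $p\in\Z^n$ such that
$h'(I_0)=p/q$. Put $T=2\pi q$. Then $T\le\eta^{-4}$ and $1\le Th''\le\eta^{-5}$.

Consider a solution issuing from $(\theta,I)$ with $I\in B_{\eta/4}(I_0)$. For
$0\le t\le T$ its action changes by $O(\eta^{21})$. Its variational equation is
$\dot Y=(L+O(\eta^{20}))Y$, where
$$
L=\begin{pmatrix}0&h''(I)\\0&0\end{pmatrix},\qquad|e^{tL}|\le2\eta^{-5}.
$$
Duhamel's formula gives
$Y(T)-e^{TL}=O(\eta^{-10}\,T\,\eta^{20})=O(\eta^6)$. Hence the lifted time-$T$ map
$(\theta,I)\mapsto(\theta_+,I_+)$ satisfies
\begin{equation}\label{map}
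\theta_+=\theta+Th'(I)+O(\eta^6),\qquad I_+=I+O(\eta^6)\qquad\hbox{in }C^1 .
\end{equation}
In particular $I\mapsto\theta_+$ is strongly monotone, with constant $1/2$. So the
equation $\theta_+=\theta+2\pi p$ has a unique solution
$I=\Upsilon(\theta)\in B_{\eta/4}(I_0)$. The function $\Upsilon$ is smooth and
periodic, and $\Upsilon'=O(\eta^6)$.

The action ${\cal A}(\theta,I)=\int_0^T(I(t)\cdot\dot\theta(t)-H)\,dt$ is periodic
in $\theta$, and $d{\cal A}=I_+\cdot d\theta_+-I\cdot d\theta$. Put
$V(\theta)={\cal A}(\theta,\Upsilon(\theta))$. Then
$$
V'(\theta)=I_+(\theta,\Upsilon(\theta))-\Upsilon(\theta),
$$
and $V''=O(\eta^6)$ by (\ref{map}). A maximum point of $V$ on $\T^n$ therefore
gives a $T$-periodic solution, at which $V''\le0$.

Near this point, write ${\cal A}={\cal S}(\theta,\theta_+)$. Then
$I=-\partial_1{\cal S}$, $I_+=\partial_2{\cal S}$ and
$V(\theta)={\cal S}(\theta,\theta+2\pi p)$. The blocks of the Hessian of ${\cal S}$
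satisfy ${\cal S}_{21}={\cal S}_{12}^T$ and
$$
V''={\cal S}_{11}+{\cal S}_{12}+{\cal S}_{21}+{\cal S}_{22},\qquad
-{\cal S}_{12}=(\partial_I\theta_+)^{-1}=(Th'')^{-1}+O(\eta^6).
$$
Let $z$ be a multiplier and let $u$ be the $\theta$-component of a complex
eigenvector. Since $\partial_I\theta_+$ is invertible, $u\neq0$, and we take
$|u|=1$. The linearized equations give
$$
\big(z^2{\cal S}_{12}+z({\cal S}_{11}+{\cal S}_{22})+{\cal S}_{21}\big)u=0 .
$$
Put $\beta=-u^*{\cal S}_{12}u$ and $\sigma=2\,{\rm Re}\,\beta+u^*V''u$. Multiplying
by $u^*$ we get
$$
\beta z^2-\sigma z+\bar\beta=0 .
$$
We have ${\rm Re}\,\beta\geq\eta^5/2$ and $-C\eta^6\le u^*V''u\le0$. Hence
$0\le\sigma\le2|\beta|$, and
$$
z=\frac{\sigma\pm\ii\sqrt{4|\beta|^2-\sigma^2}}{2\beta}
$$
has modulus $1$. \qed

\section*{References}
\footnotesize
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[Ar] Arnaud, M.-C.: {\sl Type des points fixes des diff\'eomorphismes
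symplectiques de $\T^n\times\R^n$}, M\'em. Soc. Math. France 48, 1992.

[AKN] Arnold, V. I.; Kozlov, V. V.; Neishtadt, A. I.: {\sl Mathematical aspects
of classical and celestial mechanics}, third edition, Springer, 2006.

[BK] Bernstein, D.; Katok, A.: {\sl Birkhoff periodic orbits for small
perturbations of completely integrable Hamiltonian systems with convex
Hamiltonians}, Invent. Math. 88 (1987), 225--241.

[BBV] Berti, M.; Biasco, L.; Valdinoci, E.: {\sl Periodic orbits close to
elliptic tori and applications to the three-body problem}, arXiv:math/0304103.

[BC] Biasco, L.; Chierchia, L.: {\sl Singular KAM theory}, arXiv:2309.17041.

[BL] Birkhoff, G. D.; Lewis, D. C.: {\sl On the periodic motions near a given
periodic motion of a dynamical system}, Ann. Mat. Pura Appl. 12 (1933),
117--133.

[BH] Broer, H. W.; Huitema, G. B.: {\sl A proof of the isoenergetic KAM-theorem
from the ``ordinary'' one}, J. Differential Equations 90 (1991), 52--60.

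[CZ] Conley, C.; Zehnder, E.: {\sl An index theory for periodic solutions of a
Hamiltonian system}, Lecture Notes in Math. 1007, Springer, 1983, 132--145.

[EFK] Eliasson, L. H.; Fayad, B.; Krikorian, R.: {\sl Around the stability of
KAM tori}, Duke Math. J. 164 (2015), 1733--1775.

[H] Herman, M. R.: {\sl Dynamics connected with indefinite normal torsion}, in
Twist mappings and their applications, IMA Vol. Math. Appl. 44, Springer, 1992.

[N] Nekhoroshev, N. N.: {\sl An exponential estimate of the time of stability of
nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977), no. 6,
1--65.

[Ne] Newhouse, S.: {\sl Quasi-elliptic periodic points in conservative dynamical
systems}, Amer. J. Math. 99 (1977), 1061--1087.

[P] Poincar\'e, H.: {\sl Les m\'ethodes nouvelles de la m\'ecanique c\'eleste},
Tome I, Gauthier-Villars, Paris, 1892.

[P\"o] P\"oschel, J.: {\sl Integrability of Hamiltonian systems on Cantor sets},
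Comm. Pure Appl. Math. 35 (1982), 653--696.

[Ra] Ransford, T.: {\sl Potential theory in the complex plane}, Cambridge
University Press, 1995.

[R\"u] R\"ussmann, H.: {\sl \"Uber die Normalform analytischer Hamiltonscher
Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann.
169 (1967), 55--72.

[SX] Saghin, R.; Xia, Z.: {\sl Partial hyperbolicity or dense elliptic periodic
points for $C^1$-generic symplectic diffeomorphisms}, Trans. Amer. Math. Soc.
358 (2006), 5119--5138.

\end{document}
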